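# The spacelike singularity of black holes approaching Schwarzschild, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider black hole interiors for the Einstein–scalar field system that approach Schwarzschild with inverse polynomial tails. No symmetry is assumed. Under lower bounds on the tail of the scalar field and on the rotational part of the tail of the metric, we prove that the entire future boundary near timelike infinity is a spacelike curvature singularity. In particular, there is no Cauchy horizon there. The singularity does not approach that of Schwarzschild: its Kasner exponents tend to $(1,0,0)$ instead of $(-\frac13,\frac23,\frac23)$. For a scalar tail of size $v^{-p}$, the blow-up exponent of the curvature with respect to the area radius, which is $6+O(v^{-2p})$ in spherical symmetry, grows like $v^{2p}$.

## 1. Introduction

### 1.1. Background

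The Schwarzschild interior ends at a spacelike singularity, where the Kretschmann scalar is a constant multiple of $r^{-6}$. Christodoulou [Ch] showed that spacelike singularities also form in spherically symmetric collapse for the Einstein–scalar field system

$$\mathrm{Ric}[g]=2\,d\phi\otimes d\phi,\qquad \Box_g\phi=0.\tag{1.1}$$

Rotation changes this picture. A vacuum black hole that approaches a rotating subextremal Kerr solution has a Cauchy horizon emanating from timelike infinity $i^+$, however small its angular momentum [DL]. This paper concerns the borderline case of black holes that have no symmetry but lose all of their rotation in the limit.

### 1.2. Blow-up rates in spherical symmetry

Building on [AZ], An and Gajic related the strength of the singularity to the late-time tail of $\phi$.

**Theorem A** ([AG]). *Consider a spherically symmetric black hole solving (1.1), with $\partial_v\phi$ comparable to $v^{-p}$ on the event horizon, $p>1$. For large $v$, as $r\to0$, the Kretschmann scalar lies between constant multiples of $r^{-6-cv^{-2p}}$ and $r^{-6-Cv^{-2p}}$.*

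The Schwarzschild rate is thus recovered at $i^+$. In [AG, §1.6] they pose the problem of finding, outside of symmetry, the nature of the singularity near $i^+$ and the effect of the tails on the blow-up rate.

### 1.3. The singularity outside of symmetry

We solve this problem for (1.1) with nondegenerate tails. As in [DL], the data are posed on a spacelike hypersurface inside the black hole that ends at $i^+$. The coordinate $x$ along it plays the role of advanced time, and the final mass is $\frac12$.

**Theorem 1.1** (Rough version of Theorem 5.1). *Consider data for (1.1), without symmetry, that approach the Schwarzschild data on $\{r=\frac12\}$ at suitable inverse polynomial rates as $x\to\infty$. Assume that the tail of the scalar field has amplitude $\Psi\approx c_0x^{-p}$, and that the rotational part of the tail of the metric is nondegenerate. Then, near $i^+$:*

1. *The whole future boundary of the maximal development is a spacelike singularity, and every causal curve meets unbounded curvature at finite $x$.*
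2. *The area radius $r$ tends to $0$, and*
$$\mathrm{Ric}_{\mu\nu}\mathrm{Ric}^{\mu\nu}\approx r^{-\mathcal N(x)},\qquad \mathcal N(x)\approx 2c_0^{-2}x^{2p}.$$
*The Kretschmann scalar has the same rate outside a negligible set.*
3. *The Kasner exponents tend to $(1,0,0)$ as $x\to\infty$.*

**Remark 1.** In spherical symmetry the exponent is $6+2\Psi^2$, where $\phi\sim\Psi\log\frac1r$ [Li1]. Theorem 1.1 replaces $\Psi$ by $1/\Psi$, so a weaker tail produces a larger exponent.

**Remark 2.** This is not a perturbation result around the spacetimes of [AG]. The non-spherical part of the metric may be much larger than $\Psi^2$. Moreover, the solution moves far away from Schwarzschild along every timeline.

**Remark 3.** As in Theorem A, the lower bounds are assumptions. They are formulated through linear equations on exact Schwarzschild. Proposition 5.2 verifies them for an open set of data whose angular momentum decays like $x^{1-2p}$. The rate $p=4$ of Price's law is allowed. We do not derive the assumptions from asymptotically flat data.

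### 1.4. Previous work

*1.4.1. Black hole interiors.* Alexakis and Fournodavlos [AF] proved stability of the Schwarzschild singularity in polarized axisymmetry, a class in which the instability studied here is absent. Fournodavlos [Fo] constructed non-symmetric solutions backwards from a singular sphere. For rotating black holes, the Cauchy horizon of [DL] is generically a weak null singularity [LS, Gu].

*1.4.2. Cosmological singularities.* Kasner-like singularities are stable without symmetry when all exponents are positive [FRS, OPR], and these results can be localized [BOZ, FG]. They do not apply here. The exponents start near $(-\frac13,\frac23,\frac23)$ and end near $(1,0,0)$, and we have no sign information on the two small ones individually. Petersen [Pe] determined the unstable modes of vacuum Kasner spacetimes as seen by one observer. Lemma 7.2 is an elementary statement of the same kind.

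*1.4.3. Bounces and collapse at inner horizons.* The inversion $\Psi\mapsto1/\Psi$ is an instance of the heuristic bounce law of [BK]. Bounces have been established in symmetry classes in [LV, Li2], and explicit "spike" solutions are found in [Lim]. Exponents near $(1,0,0)$ occur inside spatially homogeneous charged hairy black holes [VdM]. For rotating black holes that keep accreting, Hamilton [Ha] gave numerical evidence that the inner horizon collapses to a spacelike singularity.

### 1.5. *Open problem*: the vacuum case

The scalar field is essential in Section 8. For the vacuum black holes of [DHRT] one expects the bounce of Section 7 to be followed by oscillations. That case is not treated here.

## 2. Geometric preliminaries

With $r_S=(1+e^\tau)^{-1}$, the Schwarzschild interior of mass $\frac12$ is

$$g_S=-r_S^4e^\tau d\tau^2+e^\tau dx^2+r_S^2(d\vartheta^2+\sin^2\vartheta\,d\varphi^2).$$

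The functions $\tau$ and $x$ solve the wave equation. The singularity is at $\tau=\infty$, and $i^+$ is at $x=\infty$. Along a causal curve in $\{\tau\ge0\}$, $x$ varies by at most $\int_0^\infty r_S^2\,d\tau<\frac15$.

Let $\nu_I$ be the Cartesian coordinate functions on the unit sphere, and $\nabla_{\mathbb S}$ its gradient. The *global frame* is

$$e^S_I=e^{-\tau/2}\nu_I\partial_x+r_S^{-1}\nabla_{\mathbb S}\nu_I,\qquad I=1,2,3.$$

Locally, a time-independent rotation turns it into an *adapted frame*, one with $e_1=e^{-\tau/2}\partial_x$.

## 3. System of equations

### 3.1. Propagation and constraint equations

We write $g=-N^2d\tau^2+h$, with $\Box_g\tau=0$ and $N=\frac14$ at $\tau=0$. The measure $d\mu_0=\mathrm{vol}_h/N$ is then independent of $\tau$. Let $k$ be the second fundamental form and $K=Nk=\frac12\partial_\tau h$. Transport an orthonormal frame of $h$ by $\partial_\tau e_I=-K_{IJ}e_J$, and set

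$$E_I=Ne_I,\quad a_I=E_I\log N,\quad \Phi=(\Phi_0,\Phi_I)=(\partial_\tau\phi,E_I\phi),\quad M=(\operatorname{tr}K)\mathrm{Id}-K,$$
$$\Gamma_{IJC}=Nh(\nabla_{e_I}e_J,e_C)=\epsilon_{JCB}\Gamma_{IB},\qquad D_IV_J=E_IV_J-\Gamma_{IJC}V_C .$$

The ADM equations, the variation formula for the connection, and the constraints read

$$\begin{gathered}
\partial_\tau K_{IJ}=-N^2\mathrm{Ric}[h]_{IJ}+D_Ia_J+2\Phi_I\Phi_J,\qquad \partial_\tau a_I=E_I\operatorname{tr}K+M_{IJ}a_J,\\
\partial_\tau\Gamma_{IJC}=M_{IB}\Gamma_{BJC}+D_JK_{IC}-D_CK_{IJ},\qquad \partial_\tau\log N=\operatorname{tr}K,
\end{gathered}\tag{3.1}$$

$$N^2\mathrm{Scal}[h]=|K|^2-(\operatorname{tr}K)^2+2|\Phi|^2,\qquad E_I\operatorname{tr}K=D_JK_{JI}+M_{IJ}a_J-2\Phi_0\Phi_I .\tag{3.2}$$

Here $|\Phi|$ is the Euclidean norm. Substituting (3.2) into (3.1) and adding the wave equation, we obtain

$$\begin{aligned}
\partial_\tau K_{IB}&=-G_{IB}+D_Ia_B+\tfrac12\delta_{IB}\big((\operatorname{tr}K)^2-|K|^2-2|\Phi|^2\big)+2\Phi_I\Phi_B,\\
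\partial_\tau\Gamma_{IB}&=\epsilon_{IJC}D_JK_{CB}+M_{IC}\Gamma_{CB}+\epsilon_{IBC}(M_{CJ}a_J-2\Phi_0\Phi_C),\\
\partial_\tau a_B&=D_IK_{IB}+2M_{BJ}a_J-2\Phi_0\Phi_B,\\
\partial_\tau\Phi_0&=D_I\Phi_I,\qquad \partial_\tau\Phi_I=E_I\Phi_0+M_{IJ}\Phi_J,\qquad \partial_\tau E_I=M_{IJ}E_J,
\end{aligned}\tag{3.3}$$

where $G$ is $N^2$ times the Einstein tensor of $h$:

$$G_{IB}=\epsilon_{IJC}\big((E_J-a_J)\Gamma_{CB}-\Gamma_{JCP}\Gamma_{PB}+\tfrac12\epsilon_{BPQ}\Gamma_{JP}\Gamma_{CQ}\big).$$

This is a variant of the frame formulations of [ERW, BB]. Put $U=(K,\Gamma,a,\Phi)$ and $Y=(U,E)$. The right-hand side of (3.3) is quadratic in $Y$.

With $K$ regarded as a general matrix, (3.3) is symmetric hyperbolic, with speeds $0$ and $\pm(\sum_I\xi(E_I)^2)^{1/2}$ for a covector $\xi$. In fact the principal part is symmetric on each *column* $(K_{\cdot B},\Gamma_{\cdot B},a_B)$ separately. On domains with spacelike outflow boundary we therefore have existence, uniqueness, and continuation as long as $Y$ is bounded in $C^1$.

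If the data satisfy the constraints, the solution of (3.3) solves (1.1). Indeed, suppose this holds up to some time. The frame is invertible at that time, since it solves a linear ODE. Near each interior point, solve (1.1) locally and construct the gauge above. This gives a solution of (3.3) with the same data, so the property persists by uniqueness. In particular, we may rotate the frame by any time-independent rotation.

### 3.2. Two constant states

Let $K_Q=\mathrm{diag}(\frac12,-1,-1)$, the limit of Schwarzschild in an adapted frame. Let $K_T=\mathrm{diag}(-\frac12,0,0)$, which is flat Kasner. Denote by $\mathsf L$ the linearization of the undifferentiated terms in the equations for $U$.

**Lemma 3.1.**

*(i) At $U=(K_Q,0,0,0)$, the "twist" $\mathfrak t=\Gamma_{22}+\Gamma_{33}$ satisfies $\mathfrak t\circ\mathsf L=\mathfrak t$. The vector $Y_u$ with $\Gamma=\mathrm{diag}(-1,1,1)$ and all other entries zero has eigenvalue $1$, and $e^{\tau\mathsf L}$ is bounded on $\ker\mathfrak t$ for $\tau\ge0$.*

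*(ii) Let $|\cdot|_\mu$, $0<\mu<1$, be the Euclidean norm with the column $B=1$ multiplied by $\mu$. The principal part of (3.3) is symmetric for this norm. At $U=(K_T,0,0,0)$ we have $\langle V,\mathsf LV\rangle_\mu\le C\mu|V|^2_\mu$.*

*Proof.* Linearize at $\mathrm{diag}(\kappa_I)$, and let $M_I$ be the diagonal entries of $M$. For $(I,B,C)$ cyclic, put $\mathfrak m=(\kappa_C-\kappa_I)\Gamma_{IB}+(\kappa_B-\kappa_C)\Gamma_{BI}+M_Ca_C$. Without summation, $\dot V=\mathsf LV$ reads

$$\dot K=\Big(\sum_JM_JK_{JJ}\Big)\mathrm{Id},\qquad (\Gamma_{II}+\Gamma_{BB})^{\cdot}=2\kappa_C(\Gamma_{II}+\Gamma_{BB}),\qquad\dot\Phi_0=0,\qquad\dot\Phi_I=M_I\Phi_I,$$
$$\dot\Gamma_{IB}=M_C\Gamma_{IB}+\mathfrak m,\qquad\dot\Gamma_{BI}=M_C\Gamma_{BI}-\mathfrak m,\qquad\dot a_C=M_Ca_C+\mathfrak m .$$

Hence $\dot{\mathfrak m}=(M_C+2\kappa_C)\mathfrak m$. At $K_Q$, the numbers $M_C$, $M_C+2\kappa_C$ and $\sum_JM_J$ are all negative. This gives (i).

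At $K_T$, columns $2$ and $3$ form a closed system, with quadratic form

$$-\tfrac12(K_{22}+K_{33})^2-\tfrac12(\Gamma_{22}+\Gamma_{33})^2-\tfrac12(\Gamma_{23}-\Gamma_{32})^2-a_2^2-a_3^2 .$$

Column $1$ acts on itself diagonally with nonpositive entries, and so does $\Phi$. The forcing of column $1$ by the other two contributes $C\mu|V|_\mu^2$. ∎

### 3.3. The bounce solutions

The Carter–Plebański metrics [Ca, Pl] include the vacuum solutions

$$\rho^2\Big(\frac{dr^2}{b^2-r}+\frac{dl^2}{b^2}\Big)+\frac{b^2}{\rho^2}(dt+r^2d\sigma)^2-\frac{b^2-r}{\rho^2}(dt-l^2d\sigma)^2,\qquad\rho^2=r^2+l^2 .$$

Put $r=b^2+e^{-\tau}$, $l=\ell_0+by_2$ and $\sigma=y_3/b$, and replace $t$ by $t+\ell_0^2y_3/b$. Then $\tau$ is harmonic and $N=\rho e^{-\tau/2}$. An orthonormal frame is $F_I/N$, where

$$F_1=(r^2+\ell_0^2)\partial_t-b\partial_3,\qquad F_2=e^{-\tau/2}\partial_2,\qquad F_3=e^{-\tau/2}\big(\partial_3+(2\ell_0y_2+by_2^2)\partial_t\big).$$

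These formulas remain regular at $b=0$. With $\lambda=e^\tau l$, $\beta=e^{\tau/2}b$ and $u+iv=2/(1+\beta^2-i\lambda)$, we compute

$$\begin{gathered}\partial_\tau F_1=-u(F_1+\beta F_3),\qquad\partial_\tau F_2=-\tfrac12F_2,\qquad\partial_\tau F_3=-\tfrac12F_3,\\ [F_2,F_3]=v(F_1+\beta F_3),\qquad F_2\log N=\tfrac12\beta v .\end{gathered}\tag{3.4}$$

The other brackets and the other $F_I\log N$ vanish. To obtain a transported frame, rotate $(F_1,F_3)$ by the angle $\psi=\int_{-\infty}^\tau\frac12u\beta\,d\tau$.

Nothing depends on $t$, so dropping the $\partial_t$-components of the frame leaves a solution of (3.3). We may let $\ell_0$ depend on a parameter $y_1$, and rotate the $(y_2,y_3)$-plane. Every affine function

$$\ell_*(y)=\ell_0+b_1y_1+b_2y_2+b_3y_3,\qquad b=(b_2,b_3),$$

thus gives a solution $Y_*$ of (3.3) on $\mathbb R^3$, with $\Phi=0$ and a degenerate frame. The solution with $\ell_*=0$ is called $Y_Q$. Two properties can be read off from (3.4).

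**(M1)** $(U_*,e^{\tau/2}E_*)$ is a smooth function of $\lambda=e^\tau\ell_*$ and $\beta=e^{\tau/2}b\in\mathbb R^2$. All its derivatives are bounded for $|\beta|\le1$. Its Taylor expansion at the origin is $Y_Q+\lambda Y_u+O(\lambda^2+|\beta|)$, and $\mathfrak t(U_*)=2\lambda+O(\lambda^2+|\beta|^2)$.

**(M2)** Let $b_3=0$. Suppose that, at a time $\tau_f$ and on some region, $|\lambda|+|\beta|^2$ is bounded above and away from zero, and $e^{\tau_f/2}b_1$ is bounded. Rotate the frame by the time-independent angle $-\psi(\infty)$, and use coordinates $\xi=e^{\tau_f/2}y$. Then $Y_*$ converges to the constant state
$$U=(K_T,0,0,0),\qquad E=(-e^{\tau_f/2}b_2\,\partial_{\xi_3},0,0)$$
at the rate $e^{-(\tau-\tau_f)/2}$, together with all its $\xi$-derivatives.

## 4. Initial data

Fix exponents satisfying

$$p>0,\qquad \tfrac43p<s\le2p,\qquad s\le q<\tfrac54s .\tag{4.1}$$

For example, $(p,s,q)=(4,7,7)$ and $(4,7,8)$ are admissible. We consider smooth solutions of the constraints on a half-cylinder $\Sigma=[x_{\min},\infty)\times\mathbb S^2$, placed at $\tau=0$. The upper bounds are as follows.

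**(H1)** With all derivatives, $h-h_S$ and $k-k_S$ are $O(x^{-s})$, while $d\phi$ and the normal derivative of $\phi$ are $O(x^{-p})$.

The initial frame is $(h_S^{-1}h)^{-1/2}e_I^S$. We again call the frame transported from it the global frame.

The lower bounds involve two linear problems on exact Schwarzschild.

- Let $\Phi^\flat$ solve the equations for $\Phi$ in (3.3), with data $\Phi|_{\tau=0}$.
- Let $Y^\flat=(K^\flat,\Gamma^\flat,a^\flat,E^\flat)$ solve the linearization of the remaining equations, keeping the terms quadratic in $\Phi^\flat$ as a source. Its data are the given data minus those of Schwarzschild.

Define the *scalar amplitude* and the *twist amplitude* by

$$\Psi=\lim_{\tau\to\infty}\Phi_0^\flat,\qquad \ell=\tfrac12\lim_{\tau\to\infty}e^{-\tau}\mathfrak t^\flat,\qquad\text{where }\ \mathfrak t^\flat=(\delta_{IJ}-\nu_I\nu_J)\Gamma^\flat_{IJ}.$$

In spherical symmetry $\ell=0$. For linearized Kerr, $\ell$ is the Kerr parameter times $\cos\vartheta$, up to sign (Appendix A).

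Throughout, $x_0$ is large and

$$L=\log x_0,\qquad\varepsilon=x_0^{-s}.$$

Note that $x_0^{-2p}\le\varepsilon$. Unless indicated, implicit constants do not depend on $x_0$ or $\tau$.

**Lemma 4.1.** *The limits exist. In every $C^j(\{|x-x_0|\le4\})$ we have $\Psi=O(x_0^{-p})$ and*
$$\Phi^\flat=(\Psi,0)+O\big(x_0^{-p}(1+\tau)e^{-\tau/2}\big),\qquad \mathfrak t^\flat=2e^\tau\ell+O(\varepsilon e^{\tau/2}),\qquad E^\flat=O(\varepsilon e^{\tau/2}).$$

*Proof.* Both $V=\Phi^\flat$ and $V=(K^\flat,\Gamma^\flat,a^\flat,e^{\tau/2}E^\flat)$ satisfy symmetric hyperbolic systems

$$\partial_\tau V=\mathcal AV+O(e^{-\tau/2})(V,\partial V)+\text{source},$$

where $\mathcal A$ is smoothly conjugate to a constant matrix. By Lemma 3.1(i), $e^{\tau\mathcal A}$ is $O(1)$ in the first case and $O(e^\tau)$ in the second.

Energy estimates bound every $C^j$ norm by the data times $C_je^{A\tau}$. The rate $A$ is independent of $j$, because commutators are either of lower order or $O(e^{-\tau/2})$.

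Now treat the derivative terms as a forcing in Duhamel's formula. This lowers $A$ by $\frac12$ for all $j$, until the rate of $e^{\tau\mathcal A}$ is reached. So $V=O(x_0^{-p})$ in the first case and $V=O(\varepsilon e^\tau)$ in the second. Finally, integrate the equations for $\Phi^\flat$ once more, and also $\partial_\tau\mathfrak t^\flat=\mathfrak t^\flat+O(\varepsilon e^{\tau/2})$. ∎

For the scalar wave equation, such asymptotics are due to Fournodavlos and Sbierski [FS]. We assume that there are $c_0,c_1,\eta_0>0$ such that, for large $x$:

**(H2)** $|x^p\Psi-c_0|\le\eta_0c_0$.

**(H3)** $|\ell|+|\nabla_{\mathbb S}\ell|\ge c_1(x^{-q}+|\partial_x\ell|)$.

Thus $\ell$ may vanish, but only transversally on each sphere.

## 5. Precise statements of the main theorems

Let $4\pi r(\tau,x)^2$ be the area of the sphere on which $\tau$ and $x$ are constant.

**Theorem 5.1.** *Given (4.1), there are $\eta_*,C>0$ with the following property. For data satisfying (H1)–(H3) with $\eta_0\le\eta_*$, there is an $x_1$ such that:*

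*(i) The solution exists on $[0,\infty)_\tau\times\{x>x_1-1\}$. This region contains the causal future of $\Sigma\cap\{x>x_1\}$ in the maximal globally hyperbolic development.*

*(ii) Let $\gamma$ be a future-inextendible causal curve starting in $\Sigma\cap\{x>x_1\}$. It has finite length, $\tau\to\infty$ along it, $x$ varies by less than $\frac12$, and its spatial position converges to a point $y(\gamma)$. The boundary is spacelike in the following sense: $I^-(\gamma)$ meets $\Sigma$ in a bounded set, and $I^-(\gamma)\subset I^-(\gamma')$ implies $y(\gamma)=y(\gamma')$.*

*(iii) As $\tau\to\infty$, we have $r\to0$, and the scalar curvature blows up locally uniformly in $x$. Put $\mathcal N(x)=2c_0^{-2}x^{2p}$. For each $x>x_1$ and all large $\tau$,*
$$r^{-(1-C\eta_0)\mathcal N(x)}\le\mathrm{Ric}_{\mu\nu}\mathrm{Ric}^{\mu\nu}\le r^{-(1+C\eta_0)\mathcal N(x)} .$$

*(iv) The same upper bound holds for $|R_{\alpha\beta\mu\nu}R^{\alpha\beta\mu\nu}|$. In each bounded range of $x$, we have $R_{\alpha\beta\mu\nu}R^{\alpha\beta\mu\nu}\ge\mathrm{Ric}_{\mu\nu}\mathrm{Ric}^{\mu\nu}$ outside a set of finite $d\tau\,d\mu_0$-measure.*

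*(v) The eigenvalues of $k/\operatorname{tr}k$ tend to $(1,0,0)$ as $x\to\infty$, uniformly in $\tau\ge C\log x$.*

By (iii), none of these curves acquires an endpoint in a $C^2$ extension.

**Proposition 5.2.** *Let $p>\frac32$, $s=q=2p-1$ and $c_0,\eta_0>0$. Then there are data satisfying (H1)–(H3). For these exponents, the conditions persist, with $2\eta_0$ in place of $\eta_0$, under perturbations that are small in the weighted norms of (H1).*

## 6. Main ideas in the proof

**6.1. The bounce.** In the past of one timeline, and at the scale of its horizon, the Schwarzschild singularity has four exponentially growing modes in our coordinates: the twist and its gradient. The solutions $Y_*$ account for exactly these. We therefore let the solution select $\ell_*$ at the time when it leaves Schwarzschild. It then follows $Y_*$, with an error of almost $\varepsilon$, into the flat state $K_T$. Near $\{\ell=0\}$ spatial derivatives matter at leading order, and $Y_*$ captures them.

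**6.2. The collapse.** Near $K_T$, propagation survives in only one spatial direction. The equations reduce to $1+1$ dimensions up to exponentially small errors. The scalar field forces both null expansions to equal about $-2\Psi^2$, and a maximum principle keeps them there.

The resulting decay rate $\Psi^2$ degenerates at $i^+$, so we cannot rely on it to absorb losses in energy estimates. We let derivatives grow at a small fixed rate instead. The weighted norm of Lemma 3.1(ii) keeps that rate far below the decay rate $\frac12$ of the errors.

## 7. Estimates through the bounce

Fix $s'\in(\frac43p,s)$ and put

$$\delta=x_0^{-s'},\qquad T_1=(2q+2s+1)L,\qquad T=C_*L,$$

where $C_*\ge2T_1/L$ is any fixed constant. Near a point $y_0\in\Sigma$ we use coordinates $y$, where $y_1=x-x(y_0)$ and $(y_2,y_3)$ are normal coordinates on the unit sphere.

**Proposition 7.1.** *For large $x_0$, the solution exists on $[0,T]\times\{|x-x_0|\le3\}$, with $|\operatorname{tr}K|\le2$ and $\int_0^T\sup|E(x)|\,d\tau\le\frac14$. For each $y_0$ in this region there are $\tau_f\in[s'L,T_1]$, a number $|b|\le\min(\delta,e^{-\tau_f/2})$ and a time-independent rotation $O$ of the frame with the following property. In the rotated frame and the coordinates $\xi=e^{\tau_f/2}y$,*
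$$\|U-(K_T,0,0,(\Psi(y_0),0))\|+\|E-(-e^{\tau_f/2}b\,\partial_{\xi_3},0,0)\|\le\delta/L\quad\text{in }C^{10}(|\xi|\le1)$$
*for $T_1\le\tau\le T$. The rotation $O$ is the product of a function of $y$ and a function of $(\xi_1,\xi_2)$, both with bounded derivatives.*

### 7.1. A linear estimate

Let $\mathbb B$ be the unit ball. Extend the matrix $\mathsf L$ at $K_Q$ to the frame components by $M+\frac12=\mathrm{diag}(-\frac32,0,0)$. Let $\mathsf PW$ be $W$ minus the affine multiple of $Y_u$ for which $\mathfrak t(\mathsf PW)$ and its gradient vanish at $\xi=0$.

**Lemma 7.2.** *Let $m$ be large and $\|\cdot\|=\|\cdot\|_{H^m(\mathbb B)}$. Suppose that*
$$\partial_\tau W+\tfrac12\xi\cdot\partial W=\mathsf LW+\mathcal A^i\partial_iW+\mathcal BW+F$$
*on $[\tau_0,\tau_*]\times\mathbb B$, where $\tau_*-\tau_0\lesssim L$, the $\mathcal A^i$ are symmetric, and $\|\mathcal A\|+\|\mathcal B\|\lesssim L^{-2}$. Then*
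$$\|W(\tau)\|\lesssim e^{\tau-\tau_0}\|W(\tau_0)\|+\int_{\tau_0}^\tau e^{\tau-\tau'}\|F\|\,d\tau' .\tag{7.1}$$
*If $W(\tau_*)=\mathsf PW(\tau_*)$, then*
$$\sup\|W\|\lesssim\|\mathsf PW(\tau_0)\|+\int_{\tau_0}^{\tau_*}\|F\|\,d\tau .\tag{7.2}$$

*Proof.* The boundary of $\mathbb B$ is outflowing. Commuting with $\partial^m$ produces a damping $m/2$, so for large $m$

$$\tfrac d{d\tau}\|\partial^mW\|_{L^2}\le-\|\partial^mW\|_{L^2}+CL^{-2}\|W\|+\|F\| .$$

Note also that $\partial^mW=\partial^m\mathsf PW$.

In $H^{m-1}$ we use Duhamel's formula for the semigroup $W\mapsto e^{\tau\mathsf L}W(e^{-\tau/2}\,\cdot)$. The forcing is at most $CL^{-2}\|W\|+\|F\|$, and the semigroup commutes with $\mathsf P$. On $\ker\mathsf P$ it has the rates $1$ and $\frac12$, so it is bounded backwards in time there. On the range of $\mathsf P$ it is bounded forwards in time. This follows from Lemma 3.1(i), since the dilation gains $e^{-\tau}$ on functions vanishing to second order.

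Grönwall's inequality gives (7.1). For (7.2), integrate $\mathsf PW$ from $\tau_0$ and $W-\mathsf PW$ from $\tau_*$, and absorb the term $CL^{-1}\sup\|W\|$. ∎

Fix $m\ge12$ such that the lemma holds for both $m$ and $m-1$.

### 7.2. Proof of Proposition 7.1

Let $Y_S$ be the Schwarzschild solution with $\Phi^\flat$ as its scalar component. It solves (3.3) up to $O(\varepsilon)$. Let $V$ denote the metric components of $Y-Y_S$, minus $Y^\flat$.

**Step 1: early times.** Let $\tau_0=8\log L$. On $[0,\tau_0]\times\{|x-x_0|\le4\}$, standard energy estimates lose only $e^{C\tau_0}=L^C$. Hence, in $C^{m+1}$,

$$Y-Y_S=O(\varepsilon L^C),\qquad V=O(\varepsilon^{3/2}L^C).\tag{7.3}$$

**Step 2: leaving Schwarzschild.** Fix $y_0$. Apply the time-independent rotation that takes $e^S$ to the adapted frame which is radially parallel on the sphere. Use the coordinates $\xi=L^{-2}e^{\tau/2}y\in\mathbb B$, and take the $\xi$-components of $E$ as unknowns. This adds $\frac12\xi\cdot\partial$ to $\partial_\tau$, and $\frac12E$ to the right-hand side of the frame equation. By Section 2 and Lemma 4.1, for $\tau_0\le\tau\lesssim L$ and in $C^{m+1}(\mathbb B)$,

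$$Y_S-Y_Q=O(L^4e^{-\tau})\ \text{ in the metric components},\qquad\Phi^\flat=(\Psi(y_0),0)+O(\varepsilon^{1/2}L^2e^{-\tau/2}).\tag{7.4}$$

Let $\tau_b$ be the first time at which $\|Y-Y_S\|=L^{-2}$, or $3qL$ if there is no earlier such time. By (M1) and the inverse function theorem, there is an $\ell_*$ such that

$$W=Y-Y_S-(Y_*-Y_Q)$$

satisfies $W=\mathsf PW$ at $\tau_b$. Moreover, on $[\tau_0,\tau_b]$,

$$\|Y_*-Y_Q\|\approx z(\tau):=e^\tau|\ell_0|+L^2e^{\tau/2}(|b|+|b_1|)\lesssim L^{-2}.$$

All frames are $O(L^{-2})$ in these coordinates, so $W$ satisfies an equation as in Lemma 7.2. The forcing consists of the error of $Y_S$ and of terms bilinear in $Y_S-Y_Q$ and $Y_*-Y_Q$. The constant $(\Psi(y_0),0)$ does not contribute to the latter. Since $z\le\min(1,z(\tau_0)e^{\tau-\tau_0})$, (7.4) gives

$$\|F\|\lesssim\varepsilon+L^{-4}z(\tau_0)+L^2\varepsilon^{1/2}z(\tau_0)^{1/2}\lesssim\varepsilon L^C+L^{-4}z(\tau_0).$$

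By (7.3) and (M1), we also have $\|\mathsf PW(\tau_0)\|\lesssim\varepsilon L^C+L^{-2}z(\tau_0)$ and $z(\tau_0)\lesssim\|W(\tau_0)\|+\varepsilon L^C$. Therefore (7.2) yields

$$\sup_{[\tau_0,\tau_b]}\|W\|+z(\tau_0)\lesssim\varepsilon L^C .\tag{7.5}$$

In particular, $\tau_b\ge sL-C\log L$.

**Step 3: identifying $\ell_*$.** Let $\tau_1=\frac12sL$, so that $e^{\tau_1}=\varepsilon^{-1/2}$. Passing between the adapted and global frames is a pointwise linear map on $Y$ with bounded coefficients. After a constant rotation, $Y_S=Y_Q+O(L^{-2})$ on $\mathbb B$ in the global frame too.

So $V$ satisfies an equation as in Lemma 7.2, with $m-1$ in place of $m$. By (7.5), its forcing is $O(L^C(\varepsilon^2e^{2\tau}+\varepsilon^{3/2}))$. From (7.1) and (7.3) we get $V(\tau_1)=O(\varepsilon L^C)$.

We now compare twists at time $\tau_1$, in the adapted frame.

- The twist of $Y^\flat$ is $\mathfrak t^\flat+O(E^\flat)=2e^{\tau_1}\ell+O(\varepsilon e^{\tau_1/2})$ in $C^1_y$.
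- The twist of $Y_*$ is $2e^{\tau_1}\ell_*+O(z^2)$ in $C^1_\xi$, and $z(\tau_1)^2\lesssim\varepsilon L^C$.
- The two differ by $O(\varepsilon L^C)$ in $C^1_\xi$, by the bounds on $V$ and $W$.

Hence, at $y_0$,

$$|\ell_*-\ell|+|\partial_y(\ell_*-\ell)|\lesssim\varepsilon L^Ce^{-\tau_1/2}=\varepsilon^{5/4}L^C=o(x_0^{-q}).$$

Assumption (H3) now gives

$$|\ell_0|+|b|\gtrsim x_0^{-q}+|b_1| .\tag{7.6}$$

Since $z(\tau_b)\lesssim L^{-2}$, this excludes $\tau_b=3qL$. Thus $z(\tau_b)\approx L^{-2}$.

**Step 4: the bounce.** Define $\tau_f$ by $e^{\tau_f}(|\ell_0|+|b|^2)=1$. By (7.6),

$$0<\tau_f-\tau_b\lesssim\log L,\qquad\tau_f\le2qL+C,\qquad e^{\tau_f/2}|b_1|\lesssim|\beta(\tau_f)|+o(1).$$

On $[\tau_b,\tau_f]$, use $\xi=e^{\tau/2}y$ on the ball $|\xi|\le L^2$. Redefine $W=Y-Y_*$, where $Y_*$ now carries the scalar component $(\Psi(y_0),0)$ and solves (3.3) up to $O(\varepsilon)$.

By (7.4) and (7.5), $W(\tau_b)=O(\varepsilon L^C)$ in $H^m$. By (M1), $Y_*$ and its $\xi$-derivatives are uniformly bounded, and the boundary is outflowing. The energy estimate therefore gives $W(\tau_f)=O(\varepsilon L^C)$.

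**Step 5: approaching flat Kasner.** Rotate the axes so that $b_3=0$, and pass to the frame and the fixed coordinates of (M2). With $\sigma=\tau-\tau_f$, work on the box

$$|\xi_1|,|\xi_2|\le2+4e^{-\sigma/2}-\sigma L^{-2},\qquad|\xi_3|\le\tfrac12L^2-3\sigma .$$

At time $\tau_f$ we have $|\lambda(0)|+|\beta|^2=1$, and $|\lambda-\lambda(0)|\lesssim|\beta|+o(1)$ on the box. So (M2) applies. The speeds of $Y_*$ in the three coordinate directions are at most $0$, $e^{-\sigma/2}$ and $\sqrt2$. Hence the boundary is outflowing as long as $|W|\ll L^{-2}$.

Let

$$\mathcal E^2=\sum_{j\le m}\int\big(|\partial^jW_U|_\mu^2+\mu^4|\partial^jW_E|^2\big)\,d\xi .$$

At the limiting constant state, $M\le0$, and $W_E$ does not enter the linearized equation for $W_U$. Lemma 3.1(ii) therefore gives

$$\tfrac d{d\tau}\mathcal E\le C\mu\mathcal E+C_\mu\big(e^{-\sigma/2}+\varepsilon^{1/2}+\mathcal E\big)\mathcal E+\varepsilon L^C .$$

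Choose $\mu$ with $C\mu C_*<\frac12(s-s')$. Then $\|W\|_{H^m}=o(\delta/L)$ up to time $T$. For $\tau\ge T_1$ we also have $e^{-\sigma/2}\le\varepsilon$, which proves the asserted estimate.

The solutions constructed around different points agree by uniqueness. The bound on $\operatorname{tr}K$ follows from Section 2 and (3.4). The bound on $E(x)$ follows from Step 1 and from $|E|\lesssim e^{-\min(\tau,\tau_f)/2}$ in the $y$-coordinates. ∎

### 7.3. The surviving direction

Return to the global frame. Identify $\{|x-x_0|\le3\}$ with a fixed shell in $\mathbb R^3$, with Cartesian derivatives $\partial_i$.

Let $w$ solve $\partial_\tau w=Mw$, where $w(T_1)$ is a unit eigenvector field of $K(T_1)$ for the eigenvalue near $-\frac12$. Such a field exists because the shell is simply connected. Define

$$f=|w|,\qquad n=w/f,\qquad E_n=n_IE_I=fX .$$

**Corollary 7.3.** *On $[T_1,T]$,*
$$|K+\tfrac12n\otimes n|+|\Gamma|+|a|+|\Phi-(\Psi,0)|+|EU|+|En|+|EEn|+|f-1|+\|X\|_{C^1}\lesssim\delta .$$
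*Moreover $|X(x)|\lesssim\delta^{3/2}$, and $\|(U,E,n,f,X)\|_{C^9}\le x_0^C$ with $C$ independent of $C_*$.*

*Proof.* In the frame and coordinates of Proposition 7.1, we have $w=\pm(1,0,0)+O(\delta)$ and $X=\mp e^{\tau_f/2}b\,\partial_{\xi_3}+O(\delta)$ in $C^{10}$. The form of $O$ and the bound $|b|\le\delta$ give $EO=O(\delta)$ in $C^{10}_\xi$. Now undo the rotation and the scaling, using $e^{-T_1/2}\le e^{-\tau_f/2}\le\delta^{1/2}$. ∎

## 8. Estimates near the spacelike singularity

Put $\Psi_0=c_0x_0^{-p}$. Then $\Psi=\Psi_0(1+O(\eta_0))$ on the shell, and

$$\delta=o(\Psi_0),\qquad\delta^{3/2}=o(\Psi_0^2).$$

For $\tau\ge T$ we work on $\Sigma_\tau=\{|x-x_0|\le1+e^{-\Psi_0^2(\tau-T)}\}$. The parameters are chosen in this order: $\gamma$ small, $\eta\ll\gamma^3$, $\eta_*\ll\eta$, $C_*$ large, $x_0$ large.

A quantity is *slow* in a norm if that norm is at most $(x_0e^{\gamma\tau})^C$ for $\tau\ge T_1$, with $C$ depending only on $q$ and $s$. It is *negligible* if its product with $e^{\tau/2}$ is slow. Only finitely many exponents $C$ occur. We may thus assume that negligible quantities are at most $e^{-\tau/4}$ for $\tau\ge T/2$, and that $e^{-T/8}\le\delta^4$.

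### 8.1. Reduction to one space dimension

Let $\Pi=\mathrm{Id}-n\otimes n$, and define

$$E^\perp=\Pi E,\qquad\zeta=\Pi Kn,\qquad\Theta=\Pi K\Pi,\qquad\theta=\operatorname{tr}\Theta,\qquad H=\operatorname{tr}K .$$

Let $\chi$ be the symmetric part of $\Pi_{IC}D_Cn_J$. A subscript $n$ denotes contraction with $n$. Thus $D_n=E_n+\varpi$, where $\varpi_{JC}=-n_I\Gamma_{IJC}$ is antisymmetric. Finally, put

$$D_\pm=\partial_\tau\pm D_n,\quad S_\pm=(\Theta\pm\chi,\ \Phi_0\pm\Phi_n),\quad P_\pm=-(\theta\pm\operatorname{tr}\chi),\quad H_\pm=H\pm a_n .$$

**Lemma 8.1.** *Suppose that $|K+\frac12n\otimes n|\le\eta$ and that $Y$ is slow in $C^j$, $j\le7$. Then $n$, $f^{\pm1}$, $X$ and $(e^{\tau/2}N)^{\pm1}$ are slow in $C^j$, while $E^\perp$ and $\partial_\tau X$ are negligible in $C^j$.*

*Proof.* From $\partial_\tau w=Mw$ and $\partial_\tau E=ME$ we get

$$\partial_\tau n=-\zeta,\quad\partial_\tau f=\theta f,\quad\partial_\tau E^\perp=\big(\Pi M\Pi+n\otimes\zeta-\tfrac12n\otimes n\big)E^\perp,\quad\partial_\tau X=-\tfrac2f\,\zeta_IE^\perp_I .\tag{8.1}$$

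We have $M\le C\eta$, $\theta=O(\eta)$ and $H=-\frac12+O(\eta)$. The matrix in the third equation is $-\frac12\mathrm{Id}+O(\eta)$. Differentiating the linear ODEs for $w$, $N$ and $E^\perp$ adds only lower derivatives with slow coefficients.

The values at $T_1$ are slow by Corollary 7.3. For $N$, use that $N^2/\det E$ is independent of $\tau$ and that $|H|\le2$. Induction on the number of derivatives completes the proof. ∎

The one-form $\omega$ defined by $\omega(E_I)=w_I$ is independent of $\tau$, since both sides solve the same ODE. It is slow, and it satisfies $\omega(X)=1$ and $\omega(E^\perp_I)=0$.

**Lemma 8.2.** *Under the same assumptions with $j=7$, the following hold up to errors negligible in $C^2$, denoted by $\doteq$. First, $\zeta\doteq0$, $E_nn\doteq-\varpi n$, and*
$$K\doteq(H-\theta)n\otimes n+\Theta,\quad a\doteq a_nn,\quad\Phi_I\doteq\Phi_nn_I,\quad\Gamma_{IJC}\doteq-n_I\varpi_{JC}+n_J\chi_{IC}-n_C\chi_{IJ}.\tag{8.2}$$
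*Second,*
$$D_\mp S_\pm\doteq\tfrac12P_\pm(S_\mp-S_\pm),\tag{8.3}$$
$$D_\mp H_\pm\doteq-(P_\pm+\tfrac12P_\mp)H_\pm-\tfrac12P_\mp H_\mp-\theta^2-|\Theta|^2-2\Phi_0^2,\tag{8.4}$$
$$D_\pm P_\pm\doteq(2H_\pm-\theta)P_\pm+|\Theta\pm\chi|^2+2(\Phi_0\pm\Phi_n)^2,\tag{8.5}$$
$$\partial_\tau\varpi\doteq\theta\varpi-[\Theta,\chi].\tag{8.6}$$

*Proof.* Complete $n$ locally to a slow orthonormal basis $(n,o_2,o_3)$, with $\partial_\tau o_A$ parallel to $n$. We use the corresponding frame, and call the indices $A,A'\in\{2,3\}$ transversal.

The fields $E_A$ are negligible. Since $(e^\tau\det E)^{-1}$ is slow, the dual one-form of $E_n$ is slow, and those of the $E_A$ are $e^{\tau/2}$ times slow. Hence a structure function of the frame is negligible whenever it has more transversal indices below than above. Also $d\log N$ and $d\phi$ are slow, by integration in $\tau$. So the following are negligible in $C^6$:

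- every connection coefficient with an odd number of transversal indices;
- $a_A$ and $\Phi_A$;
- the antisymmetric part of $D_An_{A'}$.

By (8.1),

$$\partial_\tau\zeta_A=(H-\theta)\zeta_A-\Theta_{AA'}\zeta_{A'}+(\partial_\tau K)(n,o_A).$$

The last term has one transversal index. By (3.1), each of its summands therefore contains a transversal derivative or a factor from the list above. Since $H-\theta=-\frac12+O(\eta)$, it follows as in Lemma 8.1 that $\zeta$ is negligible in $C^5$. This proves the first assertions.

Dropping negligible terms, we find

$$N^2\mathrm{Ric}[h]_{AA'}\doteq\big(-D_n\chi+(a_n-\operatorname{tr}\chi)\chi\big)_{AA'},\qquad N^2\mathrm{Ric}[h]_{nn}\doteq-E_n\operatorname{tr}\chi+a_n\operatorname{tr}\chi-|\chi|^2,$$
$$D_Aa_{A'}\doteq a_n\chi_{AA'},\qquad D_AK_{nA'}\doteq\big((H-\theta)\chi-\chi\Theta\big)_{AA'}.$$

Inserting these into (3.1) gives (8.6) and

$$\partial_\tau\Theta\doteq D_n\chi+(\operatorname{tr}\chi)\chi,\qquad\partial_\tau\chi\doteq D_n\Theta+\theta\chi .$$

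The pair $(\Phi_0,\Phi_n)$ satisfies the same linear equations as $(\Theta,\chi)$. Taking sums and differences gives (8.3). Next, (3.1) and the Hamiltonian constraint give

$$\partial_\tau H\doteq E_na_n+a_n\operatorname{tr}\chi+2H\theta-\theta^2-|\Theta|^2-2\Phi_0^2,\qquad\partial_\tau a_n\doteq E_nH+\theta a_n,$$

which is (8.4). Finally, the constraints (3.2) become

$$2E_n\operatorname{tr}\chi\doteq2a_n\operatorname{tr}\chi+2H\theta-\theta^2-(\operatorname{tr}\chi)^2-|\Theta|^2-|\chi|^2-2\Phi_0^2-2\Phi_n^2,$$
$$E_n\theta\doteq(H-\theta)\operatorname{tr}\chi+\theta a_n-\Theta\cdot\chi-2\Phi_0\Phi_n .$$

Together with the trace of (8.3), they give the Raychaudhuri equations (8.5). ∎

### 8.2. Bootstrap assumptions

By Corollary 7.3, Lemma 8.2 applies on $[T_1,T]$. On $[T/2,T]$, equation (8.5) reads

$$D_\pm P_\pm=-(1+O(\delta))P_\pm+2\Psi_0^2(1+O(\eta_0)).$$

Integrating along the curves tangent to $\partial_\tau\pm E_n$, we obtain

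$$P_\pm=2\Psi_0^2(1+O(\eta_0))\quad\text{on }\Sigma_T.\tag{8.7}$$

The following assumptions therefore hold strictly at $\tau=T$. We impose them on an interval $[T,T']$:

$$|K+\tfrac12n\otimes n|+|\Gamma|+|a|+|\Phi|+|EU|\le\eta,\qquad\Psi_0^2\le P_\pm\le3\Psi_0^2,\tag{B1}$$
$$\|Y\|_{C^2(\Sigma_\tau)}\le e^{\gamma\tau}.\tag{B2}$$

Since $\theta=-\frac12(P_++P_-)$, Lemma 8.1 with $j=2$ gives

$$f\le2e^{-\Psi_0^2(\tau-T)},\qquad\|X-X(T)\|_{C^2}\le\delta^2,\qquad|E(x)|\lesssim\delta^{3/2}e^{-\Psi_0^2(\tau-T)}.\tag{8.8}$$

As $\delta^{3/2}=o(\Psi_0^2)$, the lateral boundary is spacelike and outflowing. From $E_I=w_IX+E_I^\perp$ we also get

$$[\partial_i,E_I]=f^{-1}(\partial_iw_I)E_n+O(\delta)\,\partial .\tag{8.9}$$

### 8.3. Energy estimates

**Proposition 8.3.** *Under (B1) and (B2), $Y$ is slow in $H^9$, and hence in $C^7$.*

*Proof.* For $U$, use the norm $|\cdot|_\gamma$ of Lemma 3.1(ii), with the distinguished column taken along the eigenvector of $K$ near $n$. By (B1) and (3.3), the $\partial_\tau$- and $E$-derivatives of this eigenvector are $O(\eta)$.

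For a vector $v$, put

$$|v|_*^2=f^{-2}\omega(v)^2+e^{4\gamma\tau}|v-\omega(v)X|^2 .$$

By (B1), (B2) and Lemma 8.1,

$$|v^i\partial_iU|\le C\eta|v|_*,\qquad|E_I|_*\le2,\qquad\partial_\tau|v|_*\le C\gamma|v|_*\ \text{ for fixed }v.\tag{8.10}$$

Also $|v|\lesssim|v|_*$, and $|v|_*/|v|$ is slow.

Let $Z^\alpha$ denote words in the operators $E_I$ and $\partial_i$, acting componentwise. A word has *type* $(j,i)$ if it has $j$ letters, $i$ of which are coordinate derivatives. Order the types lexicographically, and put

$$\mathcal E_{j,i}^2=\sum_{\text{type }(j,i)}\int_{\Sigma_\tau}\big(|Z^\alpha U|_\gamma^2+\gamma^4|Z^\alpha E|_*^2\big)\,d\mu_0 .$$

Apply $Z^\alpha$ to (3.3). The following terms contribute at most $C\gamma\mathcal E_{j,i}$ to $\frac d{d\tau}\mathcal E_{j,i}$.

1. *The principal part.* It is symmetric, the boundary flux has a good sign, and $\operatorname{div}_{\mu_0}E_I=O(|\Gamma|)$.
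2. *The linearized undifferentiated terms.* For $U$ we use Lemma 3.1(ii). For $E$ we use $M\le C\eta$ and (8.10).
3. *The brackets $[\partial_\tau,E_I]=M_{IJ}E_J$ and $[E_I,E_J]=O(\eta)E$*, when no other letter falls on the coefficient. In the first, $M\le C\eta$ acts as a quadratic form on the index of the letter.
4. *The term $(Z^\alpha E_I^i)\partial_iU$*, by the first bound in (8.10).
5. *The $O(\delta)$ part of (8.9)*, when no other letter falls on the bracket.

The other part of (8.9) gives a word of type $(j,i-1)$ with a slow coefficient. Every remaining term is a slow multiple of a product $Z^{\alpha_1}Y\cdot Z^{\alpha_2}Y$, with $|\alpha_1|,|\alpha_2|\le j-1$ and $|\alpha_1|+|\alpha_2|\le j+1$.

If one of these factors has at most two letters, it is slow in $L^\infty$ by (B2). Otherwise both have at most $j-2$ letters, and we use $H^1\subset L^4$. Hence

$$\tfrac d{d\tau}\mathcal E_{j,i}\le C\gamma\,\mathcal E_{j,i}+(\text{slow})\Big(1+\sum_{\text{earlier types}}\mathcal E\Big)^2 .$$

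The initial values are slow by Corollary 7.3. Induction on the type, up to $j=9$, proves the claim. ∎

Lemma 8.2 therefore holds on $[T,T']$.

### 8.4. Improving the bootstrap assumptions

The next argument is modelled on the light cone estimates for Gowdy spacetimes [Mo, Ri].

**Proposition 8.4.** *We have $P_\pm=2\Psi_0^2(1+O(\eta_0))$, $\Phi_0\pm\Phi_n=\Psi_0(1+O(\eta_0))$ and $|\Theta|+|\chi|\lesssim\delta$. The first sum in (B1) is $O(\eta_0)$.*

*Proof.* Since $P_\pm>0$ and $\varpi$ is antisymmetric, (8.3) obeys a maximum principle. Up to the time integral of the errors, the maximum of $|\Theta\pm\chi|$ over $\Sigma_\tau$ and over both signs does not increase. In the same sense, the maxima of $P_\pm$ and of $\Phi_0\pm\Phi_n$ do not increase, and their minima do not decrease. With (8.7) and Corollary 7.3, this gives the first three claims.

Equation (8.4) now reads

$$D_\mp(H_\pm+\tfrac12)=-(P_\pm+\tfrac12P_\mp)(H_\pm+\tfrac12)-\tfrac12P_\mp(H_\mp+\tfrac12)+O(\eta_0\Psi_0^2).$$

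The diagonal coefficient exceeds the other in size by $P_\pm\ge\Psi_0^2$. Thus $H_\pm=-\frac12+O(\eta_0)$. Then (8.5) gives $D_\pm P_\pm=O(\eta_0\Psi_0^2)$, and (8.6) gives $|\varpi|\lesssim\delta+\delta^2\Psi_0^{-2}=o(1)$.

For first derivatives, note that $[D_-,D_+]\doteq\theta(D_+-D_-)-2[\Theta,\chi]$, by (8.1) and (8.6). Applying $D_\pm$ to (8.3) gives

$$D_\mp(D_\pm S_\pm)\doteq(\theta-\tfrac12P_\pm)D_\pm S_\pm+O\big(\Psi_0^2|S_+-S_-|\big).\tag{8.11}$$

Since $|S_+-S_-|=O(\eta_0\Psi_0)$, we get $D_\pm S_\pm=O(\eta_0\Psi_0)$. In the same way, (8.4) and (8.6) give

$$D_\mp(D_\pm H_\pm)=(\theta-P_\pm-\tfrac12P_\mp)D_\pm H_\pm+O(\eta_0\Psi_0^2),\qquad\partial_\tau E_n\varpi=2\theta E_n\varpi+o(\Psi_0^2).$$

So $D_\pm H_\pm$ and $E_n\varpi$ are $O(\eta_0)$. Transversal derivatives are negligible, so the last claim follows from (8.2). ∎

**Proposition 8.5.** *We have $\|Y\|_{C^2}\le\frac12e^{\gamma\tau}$.*

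*Proof.* Let $V=\big(S_\pm,\ \varpi,\ \sqrt\eta\,(H_\pm+\frac12),\ \sqrt\eta\,\log f\big)$. By (8.1), (8.3), (8.4) and (8.6), each component satisfies

$$(\partial_\tau+cE_n)V_l\doteq Q_l(V),\qquad c\in\{0,\pm1\}.$$

Here $Q$ is a quadratic polynomial with $|Q'(V)|\le C\sqrt\eta$. For the components with $c\ne0$, we have $|E_nV_l|\le C\eta$ by Proposition 8.4.

Commute with words of length at most two in $E_n$ and $\partial_i$, in the order of their types, using

$$[\partial_\tau,E_n]\doteq\theta E_n,\qquad[\partial_i,E_n]=(\partial_i\log f)E_n+f\,\partial_iX .$$

All terms of the current type have coefficients $O(\sqrt\eta)$. This includes $(Z^\alpha\log f)E_nV_l$, which occurs only when $c\neq0$. The other terms are products of quantities of earlier type and of derivatives of $X$, which (8.8) bounds by $x_0^C$.

Integration along characteristics gives $\|V\|_{C^2}\le(x_0e^{\sqrt\eta\tau})^C$. Since $\partial_\tau n$ is negligible, we also have $\|n\|_{C^2}\le x_0^C$. By (8.2) and $E_I\doteq n_IfX$, we conclude that

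$$\|Y\|_{C^2}\le(x_0e^{\sqrt\eta\tau})^C,$$

with $C$ independent of $\gamma$, $\eta$ and $C_*$. The claim follows once $C\sqrt\eta<\gamma/2$ and $C_*$ is large. ∎

Both bootstrap assumptions are improved. By continuity, the solution exists for all $\tau\ge T$ and satisfies all the estimates of this section.

## 9. Causal structure and curvature estimates

*Proof of Theorem 5.1.* For each large $x_0$ we have constructed the solution on $[0,\infty)\times\{|x-x_0|\le1\}$. By uniqueness, these solutions agree on overlaps.

**Curvature.** By (1.1) and Proposition 8.4, for $\tau\ge T$,

$$\mathrm{Scal}[g]=-2\Psi_0^2N^{-2}(1+O(\eta_0)),\qquad\partial_\tau\log N=-\tfrac12+O(\eta_0).\tag{9.1}$$

Also $\mathrm{Ric}_{\mu\nu}\mathrm{Ric}^{\mu\nu}=\mathrm{Scal}[g]^2$. Part (v) follows from Corollary 7.3, (8.2) and $|\Theta|\lesssim\delta$.

**Parts (i) and (ii).** A causal curve has velocity $\partial_\tau+v^IE_I$ with $|v|\le1$. By Proposition 7.1 and (8.8), $x$ varies along it by at most $\frac14+o(1)$. So the part of our solution with $x$ large lies in the domain of dependence of $\Sigma$, and it embeds in the maximal development.

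A future-inextendible causal curve starting at large $x$ remains in this region and reaches $\tau=\infty$. By (9.1) it has finite length and cannot be continued. This proves (i).

Since $|E|$ decays exponentially in $\tau$, locally uniformly in $x$, the spatial displacement of causal curves after time $\tau$ tends to zero. This gives the limit $y(\gamma)$. If $I^-(\gamma)\subset I^-(\gamma')$, then points arbitrarily close to $\gamma(\tau)$ are joined to $\gamma'$ by causal curves. Letting $\tau\to\infty$ gives $y(\gamma)=y(\gamma')$. The bound on the variation of $x$ shows that $I^-(\gamma)\cap\Sigma$ is bounded.

**Part (iii).** On the sphere $\{x=x_0\}$, the area element is a time-independent multiple of

$$|E(x)|=\big(f^2X(x)^2+|E^\perp(x)|^2\big)^{1/2}.$$

The field $X$ converges uniformly to a continuous field $X_\infty$. It vanishes nowhere, because $\omega(X_\infty)=1$. By the hairy ball theorem it cannot be everywhere tangent to the sphere, so $X_\infty(x)\ne0$ on an open subset of the sphere.

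Since $\partial_\tau\log f=-2\Psi_0^2(1+O(\eta_0))$ and $E^\perp$ is negligible, it follows that

$$\log r=-\Psi_0^2(1+O(\eta_0))\,\tau+O_{x_0}(1).$$

By (9.1), $\log(\mathrm{Ric}_{\mu\nu}\mathrm{Ric}^{\mu\nu})=(2+O(\eta_0))\tau+O_{x_0}(1)$. This proves (iii).

**Part (iv).** By the Gauss and Codazzi equations and (1.1), the frame components of $N^2\mathrm{Riem}[g]$ are polynomials in $U$ and $EU$. They are bounded, which gives the upper bound.

For the lower bound, use (8.3) and $\operatorname{div}_{\mu_0}E_n=\operatorname{tr}\chi$ to get

$$\partial_\tau\big(|S_+|^2+|S_-|^2\big)-\operatorname{div}_{\mu_0}\big((|S_+|^2-|S_-|^2)E_n\big)\doteq\theta\,|S_+-S_-|^2 .$$

Since $\theta\le-\Psi_0^2$, we obtain $S_+-S_-\in L^2(d\tau\,d\mu_0)$. The energy estimate for the damped equation (8.11) then gives $D_\pm S_\pm\in L^2$. Subtracting the two equations (8.5) gives $a_n\in L^2$.

Let $\mathcal E_W$ and $\mathcal B_W$ be the electric and magnetic parts of the Weyl tensor. Up to sign, $\mathcal B_W$ is the symmetrized curl of $k$. By the formulas in the proof of Lemma 8.2,

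$$N^2|\mathcal B_W|\lesssim|D_n\Theta|+|a_n|+|\chi|+e^{-\tau/4},$$

so $N^2\mathcal B_W\in L^2(d\tau\,d\mu_0)$. Now

$$R_{\alpha\beta\mu\nu}R^{\alpha\beta\mu\nu}=8|\mathcal E_W|^2-8|\mathcal B_W|^2+\tfrac53\,\mathrm{Scal}[g]^2 ,$$

and $N^4\mathrm{Scal}[g]^2\ge\Psi_0^4$ by (9.1). The set where $8|\mathcal B_W|^2>\frac23\mathrm{Scal}[g]^2$ therefore has finite measure, by Chebyshev's inequality. ∎

## Appendix A. Construction of initial data

*Proof of Proposition 5.2.* For small $\kappa>0$, take

$$\phi=\frac{c_0x^{1-p}}{1-p}+\kappa x^{-p}\sin\vartheta\cos(\varphi-x),\qquad\pi=4x^{-p}\big(c_0+\kappa\sin\vartheta\sin(\varphi-x)\big).$$

Write $h_S=dx^2+\bar h$, where $\bar h$ is the round metric of radius $\frac12$, and let $\sigma_S$ be the trace-free part of $k_S$. We look for data

$$h=\psi^4h_S,\qquad k=-\tfrac23h+\psi^{-2}(\sigma_S+S),$$

with $S$ trace-free and with $\psi^{-6}\pi$ as the normal derivative of $\phi$. The constraints become

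$$\operatorname{div}S=j:=2\pi\,d\phi,\qquad-8\Delta\psi+(8-2|d\phi|^2)\psi+\tfrac83\psi^5=\big(|\sigma_S+S|^2+2\pi^2\big)\psi^{-7}.$$

**The momentum constraint.** Write $S=u(dx^2-\frac12\bar h)+dx\otimes V+V\otimes dx+\hat S$, with $V$ and $\hat S$ tangent to the spheres. With bars denoting operations on the spheres, the equation reads

$$\partial_xu+\overline{\operatorname{div}}V=j_x,\qquad\partial_xV-\tfrac12\bar\nabla u+\overline{\operatorname{div}}\hat S=\bar j .$$

We decompose into spherical harmonics.

- For degrees at least $2$, set $u=0$ and solve on each sphere, first for $V$ and then for $\hat S$.
- The even part of degree $1$ is an ODE system with eigenvalues $\pm2$. Solve it with its exponentially decaying Green's function.
- For degree $0$ and the odd part of degree $1$, integrate from $x=\infty$.

The first two parts are $O(x^{-2p})$. The spherical average of $j(\partial_\varphi)$ is a nonzero multiple of $\kappa^2x^{-2p}$, and the averages against the other two rotation fields vanish. Hence

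$$S=S_{\rm sph}+c\kappa^2x^{1-2p}\sin^2\vartheta\,dx\,d\varphi+O(x^{-2p}),\qquad c\ne0,\tag{A.1}$$

where $S_{\rm sph}=O(x^{1-2p})$ is spherically symmetric.

**The Hamiltonian constraint.** Its linearization at Schwarzschild is $-8\Delta+96$. This operator is invertible on polynomially weighted Hölder spaces on $\mathbb R\times\mathbb S^2$. Cut off $S$, $\pi$ and $d\phi$ to large $x$, and solve by contraction.

The middle term of (A.1) is orthogonal to $\sigma_S$. So $\psi-1$ is a spherically symmetric function of size $O(x^{1-2p})$, plus $O(x^{-2p})$. For large $x$ we obtain a solution of the constraints satisfying (H1).

**Verification of (H2).** Near $x=x_0$, the data for $x_0^p\Phi^\flat$ differ by $O(\kappa)+o(1)$ from those of the exact wave $c_0(x+\tau)$. By linearity and Lemma 4.1, $x^p\Psi=c_0+O(\kappa)+o(1)$.

**Verification of (H3).** Spherically symmetric terms do not contribute to $\ell$, because the twist changes sign under reflections. Terms of size $O(x^{-2p})$, including the source, contribute $O(x^{-2p})$.

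It remains to treat the middle term of (A.1), with its coefficient frozen at $x_0$. It is induced by the linearized Kerr metric

$$g_S+2J\,r_S^2(r_S^{-3}-8)\sin^2\vartheta\,dx\,d\varphi,\qquad|J|\approx x_0^{1-2p},$$

which satisfies our gauge conditions. In an adapted coframe with $e^3=r_S\sin\vartheta\,d\varphi$, the perturbations of $e^1$ and $e^3$ have the form $\alpha_1e^3$ and $\alpha_3e^1$. The metric and the transport law give

$$\alpha_1+\alpha_3\sim J\sin\vartheta\,e^{3\tau/2},\qquad\partial_\tau(\alpha_1-\alpha_3)=(\tfrac32-r_S)(\alpha_1+\alpha_3).$$

Thus $\alpha_1\sim J\sin\vartheta\,e^{3\tau/2}$, and $e^1=e^{\tau/2}\big(dx+(J+o(1))\sin^2\vartheta\,d\varphi\big)$. The twist is

$$\mathfrak t=-N\,de^1(e_2,e_3)\sim\mp2Je^\tau\cos\vartheta,$$

with the sign depending on the orientation. So $\ell=\mp J\cos\vartheta+O(x_0^{-2p})$ in $C^1$ near $x_0$, and (H3) holds with $q=2p-1$.

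Finally, the estimates of Lemma 4.1 show that $x^p\Psi$ and $x^s\ell$ depend continuously, in $C^1$, on finitely many weighted derivatives of the data. Since $q=s$, this gives the last assertion. ∎

## References

[AF] S. Alexakis, G. Fournodavlos, *Stable space-like singularity formation for axi-symmetric and polarized near-Schwarzschild black hole interiors*, arXiv:2004.00692.

[AG] X. An, D. Gajic, *Curvature blow-up rates in spherically symmetric gravitational collapse to a Schwarzschild black hole*, arXiv:2004.11831.

[AZ] X. An, R. Zhang, *Polynomial blow-up upper bounds for the Einstein-scalar field system under spherical symmetry*, Comm. Math. Phys. 376 (2020).

[BB] L. Buchman, J. Bardeen, *Hyperbolic tetrad formulation of the Einstein equations for numerical relativity*, Phys. Rev. D 67 (2003).

[BK] V. Belinskii, I. Khalatnikov, *Effect of scalar and vector fields on the nature of the cosmological singularity*, Sov. Phys. JETP 36 (1973).

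[BOZ] F. Beyer, T. Oliynyk, W. Zheng, *Localized past stability of the subcritical Kasner-scalar field spacetimes*, preprint (2025).

[Ca] B. Carter, *Hamilton–Jacobi and Schrödinger separable solutions of Einstein's equations*, Comm. Math. Phys. 10 (1968).

[Ch] D. Christodoulou, *The formation of black holes and singularities in spherically symmetric gravitational collapse*, Comm. Pure Appl. Math. 44 (1991).

[DHRT] M. Dafermos, G. Holzegel, I. Rodnianski, M. Taylor, *The non-linear stability of the Schwarzschild family of black holes*, arXiv:2104.08222.

[DL] M. Dafermos, J. Luk, *The interior of dynamical vacuum black holes I*, arXiv:1710.01722.

[ERW] F. Estabrook, R. Robinson, H. Wahlquist, *Hyperbolic equations for vacuum gravity using special orthonormal frames*, Class. Quantum Grav. 14 (1997).

[FG] A. Franco-Grisales, *Localized formation of quiescent big bang singularities*, arXiv:2604.02104.

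[Fo] G. Fournodavlos, *On the backward stability of the Schwarzschild black hole singularity*, arXiv:1504.04079.

[FRS] G. Fournodavlos, I. Rodnianski, J. Speck, *Stable Big Bang formation for Einstein's equations: the complete sub-critical regime*, arXiv:2012.05888.

[FS] G. Fournodavlos, J. Sbierski, *Generic blow-up results for the wave equation in the interior of a Schwarzschild black hole*, Arch. Ration. Mech. Anal. 235 (2020).

[Gu] S. Gurriaran, *Non-linear instability of the Kerr Cauchy horizon near $i_+$*, arXiv:2603.17911.

[Ha] A. Hamilton, *Mass inflation followed by Belinskii–Khalatnikov–Lifshitz collapse inside accreting, rotating black holes*, arXiv:1703.01921.

[Li1] W. Li, *Kasner-like description of spacelike singularities in spherically symmetric spacetimes with scalar matter*, arXiv:2304.04802.

[Li2] W. Li, *BKL bounces outside homogeneity*, arXiv:2408.12427 and arXiv:2408.12434.

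[Lim] W. C. Lim, *Non-orthogonally transitive $G_2$ spike solution*, Class. Quantum Grav. 32 (2015).

[LS] J. Luk, J. Sbierski, *The formation of a weak null singularity in the interior of generic rotating black holes*, arXiv:2604.04877.

[LV] W. Li, M. Van de Moortel, *Kasner bounces and fluctuating collapse inside hairy black holes with charged matter*, arXiv:2302.00046.

[Mo] V. Moncrief, *Global properties of Gowdy spacetimes with $T^3\times\mathbb R$ topology*, Ann. Physics 132 (1981).

[OPR] H. Oude Groeniger, O. Petersen, H. Ringström, *Formation of quiescent big bang singularities*, arXiv:2309.11370.

[Pe] O. Petersen, *The linear instability of Kasner spacetimes*, arXiv:2609.20809.

[Pl] J. Plebański, *A class of solutions of Einstein–Maxwell equations*, Ann. Physics 90 (1975).

[Ri] H. Ringström, *Existence of an asymptotic velocity and implications for the asymptotic behavior in the direction of the singularity in $T^3$-Gowdy*, Comm. Pure Appl. Math. 59 (2006).

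[VdM] M. Van de Moortel, *Violent nonlinear collapse in the interior of charged hairy black holes*, Arch. Ration. Mech. Anal. 248 (2024).
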